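# Continuous valuations without invariance: approximation, regularity and integral representation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every continuous valuation on convex bodies, with no invariance assumption, is the integral over the normal cycle of a differential form with distribution coefficients. The form can be chosen smooth exactly when the valuation is a smooth vector for the group of rigid motions. We also prove that the valuations $K\mapsto\int_{K+L}p$, with $L$ a convex body and $p$ a polynomial, span a dense subspace of all continuous valuations. This is McMullen's conjecture without translation invariance, and it answers a question of Alesker from 1999. Applications include a localization theorem for arbitrary continuous valuations and a Hadwiger theorem for equivariant valuations on Euclidean, spherical and hyperbolic space.

## 1. Introduction

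Let $n\ge2$, and let $\mathcal K^n$ be the space of nonempty compact convex subsets of $\mathbb R^n$. A function $\varphi:\mathcal K^n\to\mathbb C$ is a *valuation* if $\varphi(K\cup L)+\varphi(K\cap L)=\varphi(K)+\varphi(L)$ whenever $K\cup L$ is convex. We put $\varphi(\emptyset)=0$.

The continuous valuations form a Fréchet space $\mathrm{CV}$ under locally uniform convergence. We write $\mathrm{Val}$ for the translation invariant ones and $\chi$ for the constant valuation $1$. A valuation is *polynomial* if, for some $d$, all the functions $x\mapsto\varphi(K+x)$ are polynomials of degree at most $d$.

Let $N(K)\subset S\mathbb R^n=\mathbb R^n\times S^{n-1}$ be the normal cycle of $K$. A valuation is *smooth* if it has the form
$$\varphi_\omega(K)=\int_{N(K)}\omega$$
for a smooth $(n-1)$-form $\omega$. By Stokes' theorem this includes all smooth measures. These are Alesker's smooth valuations [A5, Thm. 5.2.2].

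### What was known

The structure of $\mathrm{Val}$ was determined by Alesker. He proved McMullen's conjecture that the valuations $\mathrm{vol}(\cdot+L)$ span a dense subspace [A2], and showed that the $\mathrm{GL}(n)$-smooth vectors are given by differential forms [A5]. Hofstätter and Knoerr [HK] reproved these results using a localization theorem for polynomial valuations, and obtained the representation by forms for $\mathrm{GL}(n)$-smooth polynomial valuations.

For general continuous valuations the corresponding statements were open.

- Alesker [A1] approximated rotation invariant continuous valuations by polynomial ones, and asked in [A1, §7] whether invariance is needed. Density of polynomial valuations was announced in [A3] and withdrawn in the introduction of [A4] because of a gap.
- Knoerr [K1] recorded in August 2026 that even approximation by Alesker's quasi-smooth valuations was unknown. This class contains all smooth and all continuous polynomial valuations. For affine-smooth $\varphi$ he proved that $\varphi(tP+x)$ is smooth up to $t=0$ for each fixed polytope $P$, without uniformity in $P$.
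- Scalar isometry invariant continuous valuations were classified in 2026 on the sphere [K1, WW, L] and on hyperbolic space [K2, F].

### Results

**Theorem A (approximation).** *The valuations $K\mapsto\int_{K+L}p(x)\,dx$, with $L\in\mathcal K^n$ and $p$ a polynomial, span a dense subspace of $\mathrm{CV}$. In particular, polynomial valuations are dense in $\mathrm{CV}$.*

The next results hold on any open set $X\subset S^n$. Let $\mathcal K(X)$ consist of the nonempty compact spherically convex subsets of $X$ that lie in an open hemisphere. Let $\mathrm{CV}(X)$ be the Fréchet space of continuous valuations on $\mathcal K(X)$. By central projection this covers $\mathbb R^n$ (a hemisphere) and $\mathbb H^n$ (a cap).

Let $SX$ be the cosphere bundle. A valuation on $X$ is *smooth* if it equals $\int_K\theta+\int_{N(K)}\omega$ for smooth forms $\theta$ on $X$ and $\omega$ on $SX$. If a Lie subgroup $H\subset \mathrm{GL}^+(n+1,\mathbb R)$ preserves $X$, we call $\varphi$ *$H$-smooth* if $\varphi(hK)$ is smooth in $h$, with all derivatives jointly continuous in $(h,K)$. Equivalently, $\varphi$ is a smooth vector of the representation $\mathrm{CV}(X)$.

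**Theorem B (regularity).** *Suppose $H$ acts transitively on $SX$. Then $\varphi\in\mathrm{CV}(X)$ is smooth if and only if it is $H$-smooth.*

Let $G$ be the group of orientation preserving affine maps of $\mathbb R^n$, with a right Haar measure. For $\rho\in C_c^\infty(G)$ put
$$(\rho*\varphi)(K)=\int_G\rho(g)\varphi(gK)\,dg,\qquad \rho*\omega=\int_G\rho(g)\,g^*\omega\,dg .$$
Since $G$ is transitive on $S\mathbb R^n$, the form $\rho*\omega$ is smooth even when $\omega$ has distribution coefficients. We write $D$ for the Rumin differential, recalled in §5.

**Theorem C (representation).**

1. *For every $\varphi\in\mathrm{CV}$ there is an $(n-1)$-form $\omega$ on $S\mathbb R^n$ with distribution coefficients such that*
$$(\rho*\varphi)(K)=\int_{N(K)}\rho*\omega\qquad\text{for all }\rho\in C_c^\infty(G),\ K\in\mathcal K^n .$$
2. *For connected $X$ there is a continuous linear map $T$ from $\mathrm{CV}(X)$ to the $n$-forms on $SX$ with distribution coefficients, with $T\varphi_\omega=D\omega$. It commutes with restrictions and with $\mathrm{GL}^+(n+1,\mathbb R)$. Its kernel is $\mathbb C\chi$, and $\varphi$ is smooth if and only if $T\varphi$ is smooth.*

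Up to sign conventions, $(x\mapsto\varphi(\{x\}),\,T\varphi)$ is a pair of currents of the kind that describes a generalized valuation [AB]. Thus continuous valuations embed into generalized valuations.

**Corollary D (Hadwiger theorem with coefficients).** *Let $X$ be $\mathbb R^n$, $S^n$ or $\mathbb H^n$. Let $H$ be a closed connected group of isometries that is transitive on $SX$, let $H_o$ be the stabilizer of a point $o$, and let $\Gamma$ be a finite-dimensional representation of $H$. Every continuous $H$-equivariant valuation $\mathcal K(X)\to\Gamma$ is smooth. The space of these valuations has the finite dimension*
$$\dim\,(\mathrm{Val}(T_oX)\otimes\Gamma)^{H_o}.$$

For trivial $\Gamma$ and $H_o=\mathrm{SO}(n)$ this recovers the spherical and hyperbolic Hadwiger theorems for convex bodies. (The versions in [K1, K2] require continuity only on polytopes, and are stronger in that respect.)

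The corollary also covers tensor valuations and the exceptional spheres. By [B1, B2], the continuous invariant valuations on $(S^6,G_2)$ and $(S^7,\mathrm{Spin}(7))$ form spaces of dimensions $12$ and $10$. They coincide with the smooth ones studied in [SW].

The next theorem removes the polynomiality hypothesis from [HK, Thm. B].

**Theorem E (localization).** *Let $U_1,\dots,U_r$ be an open cover of $S^{n-1}$. Every $\varphi\in\mathrm{CV}$ is a sum $\varphi_1+\dots+\varphi_r$ in $\mathrm{CV}$, where $\varphi_j(K)$ depends only on the restriction of the support function $h_K$ to a compact subset of $U_j$.*

**Corollary F.** *Let $\varphi\in\mathrm{CV}$.*

1. *$\varphi$ vanishes on all bodies of dimension less than $n$ if and only if it is a limit of valuations $\int_{\partial K}f(x,\nu_K(x))\,d\mathcal H^{n-1}(x)$, with $f$ smooth and odd in the outer normal $\nu_K$. (For flat bodies both sides are counted.)*
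2. *If $x\mapsto\varphi(K+x)$ is a polynomial for each $K$, then the degrees are bounded.*

Part 1 is the Klain–Schneider theorem without invariance. Part 2 answers Question 1 of [A1, §7].

The main new step is Lemma 2. Cutting by a randomly shifted lattice shows that an almost translation invariant valuation is close to a translation invariant one, *uniformly over convex bodies*. McMullen's decomposition then becomes an approximate linear recurrence across dyadic scales, which forces a uniform asymptotic expansion. Once the expansion is available, we subtract leading terms as Alesker does in [A5]. The translation invariant theory is used as an input.

## 2. Tools

We use the following known facts.

- **(F1)** (Groemer; [S, §6.2].) If $\varphi\in \mathrm{CV}$ and $\sum c_i1_{K_i}=0$ is a finite relation, then $\sum c_i\varphi(K_i)=0$.
- **(F2)** (McMullen, Hadwiger; [S, §§6.3–6.4].) $\mathrm{Val}=\bigoplus_{k=0}^n\mathrm{Val}_k$, where $\mathrm{Val}_k$ consists of the $k$-homogeneous elements, and $\mathrm{Val}_n=\mathbb C\,\mathrm{vol}$. In particular $\mathrm{Val}$ is a Banach space, normed by the supremum over the bodies in $[-1,1]^n$.
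- **(F3)** [A2] The valuations $\mathrm{vol}(\cdot+L)$ span a dense subspace of $\mathrm{Val}$.
- **(F4)** [A5, §5.1] The map $\omega\mapsto\varphi_\omega$ is continuous from smooth forms to $\mathrm{CV}$, and $\varphi_\omega(gK)=\varphi_{g^*\omega}(K)$ for $g\in G$. In particular $\varphi_\omega$ is $G$-smooth.
- **(F5)** ([A5, Thm. 5.2.1]; also [HK] with [BB].) Let $k\le n-1$. Let $\Omega_k$ be the Fréchet space of translation invariant forms of bidegree $(k,n-1-k)$ on $\mathbb R^n\times S^{n-1}$. Let $\mathrm{Val}_k^\infty$ be the space of $\mathrm{GL}(n)$-smooth vectors, topologized as a closed subspace of $C^\infty(\mathrm{GL}^+(n),\mathrm{Val}_k)$. Then $\omega\mapsto\varphi_\omega$ is a continuous surjection $\Omega_k\to\mathrm{Val}^\infty_k$.
- **(F6)** [A6] Smooth valuations on a manifold $X$ form a sheaf, and are determined by their values on small convex bodies in charts. They have a natural filtration $W_0\supset\dots\supset W_n\supset W_{n+1}=0$ with $W_k/W_{k+1}\cong C^\infty(X,\mathrm{Val}^\infty_k(TX))$. A form with $k$ factors pulled back from $X$ defines an element of $W_k$. Its class is obtained by freezing the coefficients of its part of bidegree $(k,n-1-k)$.

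Averages like the following also occur in Alesker's product [A4].

**Lemma 1.** *Let $L\in\mathcal K^n$ and let $f$ be measurable and locally bounded on $\mathbb R^n$. The maps sending $\varphi$ to*
$$K\mapsto\int\varphi((K-z)\cap L)f(z)\,dz\qquad\text{and}\qquad K\mapsto\int\varphi(K\cap (L+z))f(z)\,dz$$
*are continuous linear maps $\mathrm{CV}\to\mathrm{CV}$.*

*Proof.* Each integrand is a valuation in $K$ and vanishes unless $z\in K-L$. Let $K_j\to K$. If $z\notin K-L$, the intersections are eventually empty. If $z\in\operatorname{int}(K-L)$, then $K$ and $L+z$ cannot be separated by a hyperplane, so $K_j\cap(L+z)\to K\cap(L+z)$ by [S, Thm. 1.8.10]. The same theorem shows that the intersection is continuous in $z$ there, so the integrands are measurable.

The boundary of $K-L$ is a null set, so dominated convergence gives continuity in $K$. Continuity in $\varphi$ follows from the obvious supremum bound. ∎

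Let $Q=[0,1)^n$. Expanding the product of the functions $1_{[0,1]}-1_{\{1\}}$ gives $1_Q=\sum_F\varepsilon_F1_F$, where $F$ runs over $2^n$ closed faces of the unit cube and $\varepsilon_F=\pm1$. We abbreviate
$$\varphi(K\cap Q)=\sum_F\varepsilon_F\,\varphi(K\cap F),$$
and similarly for translates and dilates of $Q$.

For each $y$ the sets $Q+a+y$, $a\in\mathbb Z^n$, partition $\mathbb R^n$. So (F1) gives $\varphi(K)=\sum_a\varphi(K\cap(Q+a+y))$. Integrating over $y\in Q$ yields
$$\varphi(K)=\int_{\mathbb R^n}\varphi(K\cap(Q+z))\,dz .\tag{1}$$

## 3. Proof of Theorem A

**Step 1: polynomial valuations are dense.** We adapt Landau's proof of the Weierstrass theorem. Let $B_R$ be the closed ball of radius $R$ about the origin. Fix $\varphi\in\mathrm{CV}$ and $R>0$, and put $r=2R+1$. Let $p_m(z)=c_m(1-|z|^2/r^2)^m$, normalized by $\int_{B_r}p_m=1$. Define
$$\psi_m(K)=\int_{\mathbb R^n}\varphi((K-z)\cap B_{R+1})\,p_m(z)\,dz .$$
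By Lemma 1, $\psi_m\in\mathrm{CV}$. Replacing $K$ by $K+x$ amounts to replacing $p_m(z)$ by $p_m(z+x)$. Hence $\psi_m$ is polynomial of degree at most $2m$.

Let $K\subset B_R$. The integrand vanishes for $|z|>r$ and equals $\varphi(K-z)p_m(z)$ for $|z|\le1$. So, for $0<\delta<1$,
$$|\psi_m(K)-\varphi(K)|\le\sup_{|z|\le\delta}|\varphi(K-z)-\varphi(K)|+2\sup_{M\subset B_{R+1}}|\varphi(M)|\int_{\delta\le|z|\le r}p_m .$$
The first term tends to $0$ with $\delta$, uniformly in $K$, because the bodies in $B_{R+1}$ form a compact set. For fixed $\delta$ the second term tends to $0$ as $m\to\infty$.

**Step 2: the form of polynomial valuations.** For $\mu\in\mathrm{Val}$ and a polynomial $p$, put
$$[\mu,p](K)=\int\mu(K\cap(Q+z))\,p(z)\,dz .$$
Then $[\mu,p](K+x)=\int\mu(K\cap(Q+z))\,p(z+x)\,dz$. If $p$ is a monomial, (1) shows that this equals $\mu(K)p(x)$ plus terms of lower degree in $x$.

Let $\varphi\in\mathrm{CV}$ be polynomial, say $\varphi(K+x)=\sum_{|a|\le d}\mu_a(K)x^a$. By interpolation each $\mu_a$ lies in $\mathrm{CV}$. Comparing top degree terms shows that $\mu_a\in\mathrm{Val}$ for $|a|=d$. So $\varphi-\sum_{|a|=d}[\mu_a,x^a]$ has degree less than $d$, and is zero if $d=0$. By induction, $\varphi$ is a finite sum of valuations $[\mu,p]$.

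**Step 3.** It remains to show that $[\mu,p]$ lies in the closed span $\mathcal M$ of the valuations in Theorem A. By Lemma 1 and (F3) we may take $\mu=\mathrm{vol}(\cdot+L)$. For a face $F$ put $L_w=F\cap(w-L)$. Then
$$\mu(K\cap(F+z))=\mu((K-z)\cap F)=\int\chi((K-z)\cap L_w)\,dw .$$
By Fubini's theorem,
$$\int\mu(K\cap(F+z))\,p(z)\,dz=\int_{F+L}\Big(\int_{K-L_w}p(z)\,dz\Big)dw .$$
The inner integral is a bounded $\mathcal M$-valued function of $w$, continuous on the interior of $F+L$. Its integral therefore lies in $\mathcal M$. Summing over $F$ finishes the proof. ∎

## 4. Regularity for the affine group

Put $I=[-1,1]^n$. For $\varphi\in\mathrm{CV}$ and $t>0$ let
$$\delta_t(\varphi)=\sup\{|\varphi(K)-\varphi(K-z)|:\ K\subset tI,\ z\in2tI\}.$$

**Lemma 2 (stability of translation invariance).** *There is $\mu\in\mathrm{Val}$ with $|\varphi(K)-\mu(K)|\le6^n\delta_t(\varphi)$ for all $K\subset tI$.*

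*Proof.* By scaling we may take $t=1$. Put $\mu(K)=\int\varphi((K-z)\cap Q)\,dz$. This valuation is translation invariant, and continuous by Lemma 1. By (1),
$$\varphi(K)-\mu(K)=\sum_F\varepsilon_F\int\big[\varphi(M_{F,z})-\varphi(M_{F,z}-z)\big]dz,\qquad M_{F,z}=K\cap(F+z).$$
If $K\subset I$, then $M_{F,z}\subset I$, and $M_{F,z}$ is empty unless $z\in[-2,1]^n$. So each of the $2^n$ integrals has absolute value at most $3^n\delta_1(\varphi)$. ∎

For a sequence in a Fréchet space, $a_m=O(\theta^m)$ means that $\theta^{-m}a_m$ is bounded.

**Lemma 3.** *Let $\lambda_0,\dots,\lambda_n,\theta$ be distinct positive numbers, and write $q(s)=\prod_j(s-\lambda_j)=\sum_ic_is^i$. If a sequence in a Fréchet space satisfies $\sum_ic_ia_{m+i}=O(\theta^m)$, then there are vectors $b_j$ with*
$$a_m=\sum_{\lambda_j>\theta}\lambda_j^m\,b_j+O(\theta^m).$$

*Proof.* Let $S$ be the shift of sequences, and let $\ell_j$ be the Lagrange polynomials for the nodes $\lambda_j$. Then $a=\sum_ja^{(j)}$ with $a^{(j)}=\ell_j(S)a$. Since $(s-\lambda_j)\ell_j(s)$ is a constant multiple of $q(s)$, we have
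$$a^{(j)}_{m+1}-\lambda_ja^{(j)}_m=O(\theta^m).$$
So the increments of $\lambda_j^{-m}a^{(j)}_m$ are $O((\theta/\lambda_j)^m)$. If $\lambda_j>\theta$, this sequence converges to some $b_j$ with error $O((\theta/\lambda_j)^m)$. If $\lambda_j<\theta$, summing the increments gives $a^{(j)}_m=O(\theta^m)$. ∎

Write $g=(x,A)\in G$ for the map $y\mapsto x+Ay$. Let $\mathcal K_I$ be the compact space of convex bodies in $I$, and let $E=C^\infty(G,C(\mathcal K_I))$. This is a Fréchet space. Convergence in $E$ means convergence of all $g$-derivatives, locally uniformly in $g$ and uniformly in $K\in\mathcal K_I$.

For a $G$-smooth valuation $\varphi$ define $\varphi_m\in E$, $m\ge0$, by
$$\varphi_m(x,A;K)=\varphi(x+2^{-m}AK).$$
Say that $\varphi$ has *order $k$* if $\varphi_m=O(2^{-m(k-1/2)})$ in $E$. Every $G$-smooth valuation has order $0$: the sequence $\varphi_m$ is bounded, because $2^{-m}K\in\mathcal K_I$.

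**Lemma 4 (the leading term).** *Let $\varphi$ be $G$-smooth of order $k$, where $0\le k\le n$. There is a smooth map $x\mapsto\mu_x$ from $\mathbb R^n$ to $\mathrm{Val}_k^\infty$ such that, with $b(x,A;K)=\mu_x(AK)$,*
$$\varphi_m=2^{-mk}\,b+O(2^{-m(k+1/2)})\quad\text{in }E.\tag{2}$$

*Proof.* Fix a compact set $Z\subset G$ and a partial derivative $\partial$, of any order $r\ge0$, in the coordinates $(x,A)$. For $g\in Z$, the function $\psi_g(K)=\partial[\varphi(gK)]$ is a continuous valuation.

Let $t=2^{-m}$, $K\in\mathcal K_I$ and $z\in2tI$. Then
$$\varphi(g(tK-z))=\varphi_m(x-Az,A;K).$$
Apply $\partial$ and use the mean value theorem in $z$. This bounds $|\psi_g(tK-z)-\psi_g(tK)|$ by a constant times $t\,\|\varphi_m\|$. Here $\|\cdot\|$ is the $C^{r+1}$-seminorm of $E$ over the compact set $\{(x-Az,A):(x,A)\in Z,\ z\in2I\}$. Since $\varphi$ has order $k$,
$$\sup_{g\in Z}\delta_{2^{-m}}(\psi_g)=O(2^{-m(k+1/2)}).$$

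Write $\prod_{j=0}^n(s-2^{-j})=\sum_ic_is^i$. By (F2), $\sum_ic_i\mu(2^{-i}M)=0$ for all $\mu\in\mathrm{Val}$ and $M\in\mathcal K^n$. The bodies $2^{-m-i}K$ all lie in $2^{-m}I$. So Lemma 2 gives
$$\Big|\sum_ic_i\,\psi_g(2^{-m-i}K)\Big|\le6^n\Big(\sum_i|c_i|\Big)\delta_{2^{-m}}(\psi_g).$$
As $Z$ and $\partial$ were arbitrary, we have shown that
$$\sum_ic_i\varphi_{m+i}=O(2^{-m(k+1/2)})\quad\text{in }E .$$
Lemma 3 yields $\varphi_m=\sum_{j\le k}2^{-mj}b_j+O(2^{-m(k+1/2)})$. Because $\varphi$ has order $k$, the vectors $b_0,\dots,b_{k-1}$ vanish. This gives (2) with $b=b_k$.

It remains to identify $b$. Every convex body has the form $AK$ with $K\in\mathcal K_I$, and one matrix $A$ serves for any bounded family. Hence the limit
$$\mu_x(M)=\lim_m2^{mk}\varphi(x+2^{-m}M)$$
exists locally uniformly in $M$. It is a continuous valuation, and $b(x,A;K)=\mu_x(AK)$. It is translation invariant, since
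$$\mu_x(AK+v)=\lim_m2^{mk}\varphi_m(x+2^{-m}v,A;K)=b(x,A;K).$$
Shifting the index $m$ gives $\mu_x(M/2)=2^{-k}\mu_x(M)$, so $\mu_x\in\mathrm{Val}_k$ by (F2).

Finally, $\mathrm{Val}_k$ is a closed subspace of $C(\mathcal K_I)$. So $b\in E$ says that $(x,A)\mapsto\mu_x(A\,\cdot)$ is smooth with values in $\mathrm{Val}_k$. This means that $x\mapsto\mu_x$ is smooth with values in $\mathrm{Val}_k^\infty$. ∎

**Proposition 5.** *Every $G$-smooth $\varphi\in\mathrm{CV}$ is smooth.*

*Proof.* Suppose $\varphi$ has order $k\le n$. We find a smooth valuation $\psi$ such that $\varphi-\psi$ has order $k+1$. Take $\mu_x$ and $b$ from Lemma 4.

First let $k<n$. A continuous linear surjection of Fréchet spaces $F_1\to F_2$ induces a surjection $C^\infty(\mathbb R^n,F_1)\to C^\infty(\mathbb R^n,F_2)$. Indeed, $C^\infty(\mathbb R^n,F_i)=C^\infty(\mathbb R^n)\widehat\otimes_\pi F_i$, and this tensor product preserves surjections [T, Prop. 43.9, Thms. 44.1, 50.1]. So by (F5) there is a smooth family $\omega_x\in\Omega_k$ with $\varphi_{\omega_x}=\mu_x$.

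Let $\omega$ be the smooth form whose value at $(y,u)$ is the value of $\omega_y$ there, and put $\psi=\varphi_\omega$. Each $\omega_y$ is translation invariant and has degree $k$ in the differentials $dy_i$. Therefore
$$\psi(x+tAK)=t^k\int_{N(K)}\eta_{x,A,t},\qquad \eta_{x,A,t}\big|_{(y,u)}=(A^*\omega_{x+tAy})\big|_{(y,u)} .$$
The form $\eta_{x,A,t}$ is smooth in all variables, including at $t=0$, where its integral is $\mu_x(AK)$. By (F4),
$$\psi_m=2^{-mk}b+O(2^{-m(k+1)})\quad\text{in }E.$$

If $k=n$, then $\mu_x=c(x)\,\mathrm{vol}$ with $c$ smooth, and $\psi(K)=\int_Kc$ satisfies the same estimate. In both cases (2) shows that $\varphi-\psi$ has order $k+1$.

After $n+1$ subtractions we may assume that $\varphi$ has order $n+1$. Given $K$, cut it by the lattice cubes $2^{-m}(Q+a)$. By (F1), $\varphi(K)$ is a signed sum of $O(2^{mn})$ values $\varphi(x+2^{-m}M)$, with $M\in\mathcal K_I$ and $x$ in a fixed compact set. These values are uniformly $O(2^{-m(n+1/2)})$. Letting $m\to\infty$ gives $\varphi(K)=0$. ∎

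For any $\varphi\in\mathrm{CV}$ we have $(\rho*\varphi)(hK)=\int\rho(gh^{-1})\varphi(gK)\,dg$, so $\rho*\varphi$ is $G$-smooth. Also $\rho*\varphi\to\varphi$ as $\rho$ runs through an approximate identity. We obtain:

**Corollary 6.** *For every $\varphi\in\mathrm{CV}$ and $\rho\in C_c^\infty(G)$, the valuation $\rho*\varphi$ is smooth. Smooth valuations are dense in $\mathrm{CV}$.*

## 5. Proofs of Theorems B and C

Let $\alpha=\sum u_i\,dx_i$ be the contact form. It vanishes on normal cycles. For an $(n-1)$-form $\omega$ there is a unique form $\alpha\wedge\xi$ such that $D\omega=d(\omega+\alpha\wedge\xi)$ is a multiple of $\alpha$. This defines Rumin's differential operator $D$, which commutes with contact transformations.

We need a local version of the kernel theorem of Bernig and Bröcker [BB], and we follow their argument. Call a body *regular* if it has smooth boundary of positive curvature.

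**Lemma 7.**

1. *If $\varphi_\omega$ is constant near a regular body $K_0$, then $D\omega$ vanishes at every point of $N(K_0)$.*
2. *If $U\subset\mathbb R^n$ is open and convex and $D\omega=0$ on $SU$, then $\varphi_\omega$ is constant on $\mathcal K(U)$.*

*Proof.* Adding $\alpha\wedge\xi$ to $\omega$, we may assume that $D\omega=d\omega=\alpha\wedge\tau$. For regular $K$, the normal cycle is parametrized by $u\mapsto(\nabla h_K(u),u)$. Cartan's formula shows that the derivative of $\varphi_\omega$ along $h_K+sf$ is $\int_{N(K)}f\tau$. Integrating along Minkowski segments and using continuity proves part 2.

In part 1, the same formula shows that $\tau$ restricts to zero on $N(K)$ for all regular $K$ near $K_0$. Fix $(x,u)\in N(K_0)$, and perturb $h_{K_0}$ by small functions vanishing to first order at $u$. The tangent spaces at $(x,u)$ of the resulting normal cycles fill an open set of Lagrangian subspaces of $(\ker\alpha,d\alpha)$. By analyticity $\tau$ vanishes on all Lagrangian subspaces. By standard symplectic linear algebra, $\tau$ is then a multiple of $d\alpha$ on $\ker\alpha$.

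On the other hand, $d(\alpha\wedge\tau)=0$ gives $d\alpha\wedge\tau=0$ on $\ker\alpha$, so $\tau$ is primitive there. The Lefschetz decomposition forces $\tau=0$ on $\ker\alpha$. Hence $D\omega=0$ at $(x,u)$. ∎

In particular, $T\varphi_\omega:=D\omega$ is well defined on smooth valuations.

**Lemma 8.** *For every compactly supported smooth $(n-1)$-form $\beta$, the functional $\varphi\mapsto\int T\varphi\wedge\beta$ on smooth valuations is continuous for the topology of $\mathrm{CV}$.*

*Proof.* Let $\mathcal V$ be the space of smooth valuations, with its Fréchet topology as a quotient of the space of forms. It injects continuously into $\mathrm{CV}$, and $T$ is continuous from $\mathcal V$ to smooth $n$-forms. By Corollary 6 and the closed graph theorem, $\varphi\mapsto\rho*\varphi$ is continuous from $\mathrm{CV}$ to $\mathcal V$.

Fix $p\in S\mathbb R^n$ and a volume form $\mathrm v$ on $S\mathbb R^n$. The map $g\mapsto gp$ is a surjective submersion. So there is $\kappa\in C_c^\infty(G)$ such that the push-forward of $\kappa\,dg$ equals $\mathrm v$ near $\operatorname{supp}\beta$.

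Let $\lambda_i$ be a basis of the linear functionals on $\Lambda^nT^*_p(S\mathbb R^n)$. Since $g^*$ identifies the fibres at $gp$ and $p$, there are smooth functions $f_i$ on $G$ with
$$\frac{\tau\wedge\beta}{\mathrm v}(gp)=\sum_if_i(g)\,\lambda_i\big((g^*\tau)_p\big)$$
for every smooth $n$-form $\tau$. Multiply by $\kappa$, integrate over $G$, and take $\tau=T\varphi$. With $\rho_i=\kappa f_i$ we get
$$\int T\varphi\wedge\beta=\sum_i\lambda_i\big((\rho_i*T\varphi)_p\big)=\sum_i\lambda_i\big(T(\rho_i*\varphi)_p\big).$$
By the first paragraph, the right side is continuous in $\varphi\in\mathrm{CV}$. ∎

A pointwise limit of a sequence of distributions is a distribution. So by Corollary 6 and Lemma 8, $T$ extends uniquely to a weakly continuous linear map from $\mathrm{CV}$ to forms with distribution coefficients. By continuity,
$$dT\varphi=0,\qquad\alpha\wedge T\varphi=0,\qquad T(\rho*\varphi)=\rho*T\varphi .\tag{3}$$
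Moreover, for open convex $U$,
$$T\varphi=0\text{ on }SU\iff\varphi\text{ is constant on }\mathcal K(U).\tag{4}$$
For smooth $\varphi$ this is Lemma 7. In general, apply that lemma to $\rho*\varphi$ on relatively compact convex open subsets of $U$, and let $\rho$ run through an approximate identity.

### Proof of Theorem C(1)

The $n$-th cohomology of $S\mathbb R^n$ vanishes. By de Rham's theorem for currents, $T\varphi=d\omega$ for a form $\omega$ with distribution coefficients. By (3), $d(\rho*\omega)=T(\rho*\varphi)$ is a multiple of $\alpha$, so it equals $D(\rho*\omega)$. Then (4) gives
$$\rho*\varphi-\varphi_{\rho*\omega}=c(\rho)\chi$$
for a constant $c(\rho)$.

Let $f$ be the distribution on $\mathbb R^n$ obtained by subtracting from $x\mapsto\varphi(\{x\})$ the integral of $\omega$ over the fibres $N(\{x\})$. Evaluating the last identity on points gives $\rho*f=c(\rho)$. So $f$ is a limit of constants, hence a constant $c$, and $c(\rho)=c\int\rho$. Adding to $\omega$ a smooth form that represents $c\chi$ finishes the proof. ∎

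### Proof of Theorem C(2)

Let $\Omega\subset\mathbb R^n$ be open and convex, and let $U$ be a relatively compact convex open subset. Choose a convex body $L\subset\Omega$ with $\overline U\subset\operatorname{int}L$. Choose a continuous $f$ of integral $1$, supported so near $0$ that $U\subset L+z\subset\Omega$ for all $z\in\operatorname{supp}f$. The second formula of Lemma 1 then defines a continuous map $\mathrm{CV}(\Omega)\to\mathrm{CV}$ that does not change values on $\mathcal K(U)$.

It follows that (F1) holds on $\Omega$ and that smooth valuations are dense in $\mathrm{CV}(\Omega)$. For $\varphi\in\mathrm{CV}(\Omega)$, define $T\varphi$ over $U$ by applying $T$ to this extension. By (4) the result does not depend on the choices. We get a continuous map $T$ on $\mathrm{CV}(\Omega)$ that satisfies (4), the first two identities of (3), and $T\varphi_\omega=D\omega$.

On smooth valuations, $T$ commutes with orientation preserving projective isomorphisms between open convex sets. By density it does so on all continuous valuations. The transition maps between central projections are projective, so the local definitions glue to an equivariant map $T$ on $\mathrm{CV}(X)$.

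By (F1), a continuous valuation is determined by its values on small bodies. So (4) gives $\ker T=\mathbb C\chi$ for connected $X$, and (F6) shows that smoothness is a local property.

If $\varphi$ is smooth, so is $T\varphi$. Conversely, let $T\varphi$ be smooth. Over a convex chart $\Omega$ we can write $T\varphi=d\omega$ with $\omega$ smooth. Since $\alpha\wedge d\omega=0$, we have $D\omega=T\varphi$. By (4), $\varphi-\varphi_\omega$ is constant on $\mathcal K(\Omega)$. So $\varphi$ is smooth. ∎

### Proof of Theorem B

Smooth valuations are $H$-smooth, because $H$ acts smoothly on forms. For the converse it suffices to show that $T\psi$ is smooth for every $H$-smooth $\psi$. (Connectedness of $X$ was used above only to identify the kernel.)

Fix a relatively compact coordinate patch $O\subset SX$. Consider the bilinear form $(\psi,\beta)\mapsto\int T\psi\wedge\beta$, for $\psi\in\mathrm{CV}(X)$ and $\beta$ supported in $\overline O$. It is separately continuous on a product of Fréchet spaces, hence jointly continuous. So there is one integer $s$ such that every $T\psi$ has order at most $s$ on $O$.

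Let $\mathcal N$ be the $C^\infty(O)$-module generated by the coefficients of the forms $T\psi$ with $\psi$ $H$-smooth. For $Y$ in the Lie algebra of $H$, put
$$(Y\psi)(K)=\tfrac d{dt}\big|_{0}\psi(e^{tY}K).$$
This valuation is again $H$-smooth, and it is the limit in $\mathrm{CV}(X)$ of its difference quotients. Hence $T(Y\psi)$ is the Lie derivative $\mathcal L_YT\psi$.

On coefficients, $\mathcal L_Y$ acts as the vector field $Y$ plus terms of order zero. So $Y\mathcal N\subset\mathcal N$. By transitivity, the coordinate vector fields are combinations of the fields $Y$ with smooth coefficients. Thus $\mathcal N$ is closed under all partial derivatives.

All elements of $\mathcal N$ have order at most $s$, so they lie in one fixed local Sobolev space. By the Sobolev embedding theorem they are smooth. ∎

## 6. Applications

### Proof of Corollary D

If $\Phi(hK)=h\Phi(K)$, the components of $\Phi$ are $H$-smooth. By Theorem B they are smooth. By (F6) and transitivity, the equivariant elements of $W_k\otimes\Gamma$, modulo those of $W_{k+1}\otimes\Gamma$, inject into
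$$J_k=(\mathrm{Val}_k(T_oX)\otimes\Gamma)^{H_o}.$$
We show that $J_k$ is finite-dimensional and that this map is onto.

Let $k<n$. Smooth vectors are dense in $\mathrm{Val}_k$. So (F5) and averaging over the compact group $H_o$ show that the image of $(\Omega_k\otimes\Gamma)^{H_o}$ is dense in $J_k$. This image is finite-dimensional, because $H_o$ is transitive on the unit sphere. Hence it equals $J_k$.

Take a form in $(\Omega_k\otimes\Gamma)^{H_o}$. The Levi-Civita connection identifies the tangent spaces of $SX$ along the fibre over $o$ with those of $S(T_oX)$ along the fibre over $0$. Transfer the form in this way and transport it by $H$. The result is an equivariant $\Gamma$-valued form on $SX$ with $k$ horizontal factors. By (F6), its valuation has the prescribed class.

For $k=n$, an element of $\Gamma^{H_o}$ extends to an equivariant function $X\to\Gamma$, which we multiply by the Riemannian volume. Summing over $k$ gives the dimension formula. ∎

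### Proof of Theorem E

Say that $\psi$ is *carried* by a body $M$ if $\psi(K)=\psi(K\cap M)$ for all $K$. By (1) and Lemma 1, $\varphi$ is the locally finite sum of the continuous valuations
$$\varphi^a(K)=\int_{a+Q}\varphi(K\cap(Q+z))\,dz,\qquad a\in\mathbb Z^n,$$
and $\varphi^a$ is carried by $a+[0,2]^n$.

If $\rho$ is supported close enough to the identity, then $\rho*\varphi^a$ is carried by $M_a=a+[-1,3]^n$. So along an approximate identity, $\rho*\varphi^a\to\varphi^a$ uniformly on all of $\mathcal K^n$. Choose $\rho_a$ so that the valuations $\psi^a=\varphi^a-\rho_a*\varphi^a$ are carried by $M_a$ and satisfy $\sum_a\sup|\psi^a|<\infty$.

The locally finite sum $\sum_a\rho_a*\varphi^a$ is $G$-smooth, so it equals some $\varphi_\omega$. The part of $N(K)$ over an open set of directions is determined by $h_K$ on that set. So multiplying $\omega$ by a partition of unity on $S^{n-1}$ decomposes $\varphi_\omega$ as required.

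It remains to treat $\sum_a\psi^a$. Choose a complete simplicial fan $\Sigma$ such that, for each cone $\sigma\in\Sigma$, the set $\sigma\cap S^{n-1}$ lies in some $U_j$. Put $e_\sigma=(-1)^{n-\dim\sigma}$, and let $\sigma^\circ$ be the polar cone. We claim the Brianchon–Gram type identity
$$1_K=\sum_{\sigma\in\Sigma}e_\sigma1_{K+\sigma^\circ}.\tag{5}$$

Euler's relation gives $\sum e_\sigma1_\sigma=1$. Let $Z$ be a nonempty convex set, and choose a compact convex subset of $Z$ that meets the same cones. Intersecting with this subset and applying $\chi$ gives $\sum_{\sigma\cap Z\ne\emptyset}e_\sigma=1$. In particular $\sum_\sigma e_\sigma=1$.

Now $x\in K+\sigma^\circ$ exactly when $\sigma$ misses the convex set $Z=\{u:\langle x,u\rangle>h_K(u)\}$. This set is empty exactly when $x\in K$. So the right side of (5) is $1$ for $x\in K$ and $1-1=0$ otherwise, which proves (5).

Define
$$\psi_\sigma(K)=\sum_a\psi^a\big((K+\sigma^\circ)\cap M_a\big).$$
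For $K$ in a bounded family, the $a$-th term equals $\psi^a(K+(\sigma^\circ\cap B_R))$ for large $R$. It is therefore a continuous valuation. The series converges uniformly, so $\psi_\sigma\in\mathrm{CV}$. It depends only on $h_K|_\sigma$. By (5) and (F1), $\sum_a\psi^a=\sum_\sigma e_\sigma\psi_\sigma$. Grouping the terms according to the sets $U_j$ finishes the proof. ∎

### Proof of Corollary F

(1) Call a valuation *simple* if it vanishes on bodies of dimension less than $n$. The stated valuations are simple, and so are their limits.

Conversely, let $\varphi$ be simple. Then $\rho*\varphi$ is simple too, and we run the proof of Proposition 5 on it. Its leading terms $\mu_x$ are simple. By the Klain–Schneider theorem [Kl, S2], $\mathrm{Val}_k$ has no nonzero simple elements for $k\le n-2$. So nothing needs to be subtracted in those degrees.

For $k=n-1$ the subtracted form has bidegree $(n-1,0)$. Its valuation is therefore $\int_{\partial K}f(x,\nu_K)$ with $f$ smooth. Evaluating $\mu_x$ on $(n-1)$-dimensional cubes shows that $f$ is odd in $\nu$. The last step subtracts $\int_Kc=\int_{\partial K}\langle v,\nu_K\rangle$, where $\operatorname{div}v=c$. So $\rho*\varphi$ has the stated form, and $\rho*\varphi\to\varphi$ along an approximate identity.

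(2) The sets $\{K:\deg\varphi(K+\cdot)\le d\}$ are closed and translation invariant, and they cover $\mathcal K^n$. By Baire's theorem one of them has nonempty interior $\mathcal U$. Let $\psi$ be any $(d+1)$-fold difference of $\varphi$ with respect to translations. Then $\psi$ vanishes on $\mathcal U$.

Choose a regular body $K_0\in\mathcal U$. If $\rho$ is supported near the identity, then $\rho*\psi$ vanishes near every translate of $K_0$. The normal cycles of these translates cover $S\mathbb R^n$. By Corollary 6 and Lemma 7, $\rho*\psi$ is constant, hence zero. Therefore $\psi=0$, and all the degrees are at most $d$. ∎
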